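\documentclass[a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lt}{in}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\Lr}{\mathcal{L}_{\mathrm{ring}}}
\newcommand{\Lv}{\mathcal{L}_{\mathrm{val}}}
\newcommand{\ec}{\prec_\exists}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\Fq}{\mathbb{F}_q}

\title{Existential theories of henselian valued fields via a Harnack inequality}
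\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A large field is expected to be existentially closed in every extension with a rational place.
This consequence of resolution of singularities, known as (R4), is the standing hypothesis in work on the existential theory of $\Fq\ls{t}$ with a parameter for $t$.
We prove it for extensions of transcendence degree $n$ in characteristic $p$ whenever $p(p-1)>(n-1)\,n!$.
In this range we obtain an unconditional algorithm which decides whether an $n$-dimensional variety over $\Fq(t)$ has a point over $\Fq\ls{t}$,
as well as unconditional transfer and decidability results for formally smooth valuation rings and for completions of function fields.
The proof passes a curve through many independent copies of a valuation, and applies an analogue over imperfect fields of Harnack's bound for the number of ovals of a real curve.
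\end{abstract}

\maketitle

\section{Introduction}

Hilbert's tenth problem for the local field $\Fq\ls{t}$ asks for an algorithm which decides whether a variety over $\Fq(t)$ has a point in $\Fq\ls{t}$.
The problem is open. It has a positive answer for varieties defined over $\Fq$ \cite{AF16}, and Denef and Schoutens \cite{DS03} gave an algorithm in general assuming resolution of singularities.
Their assumption has since been weakened to the following. Recall that a field $K$ is \emph{large} if it is existentially closed in $K\ls{t}$, written $K\ec K\ls{t}$; equivalently, every $K$-variety with a smooth $K$-point has Zariski dense $K$-points.
\begin{enumerate}
\item[(R4)] If $K$ is large and the extension $F/K$ carries a valuation which is trivial on $K$ with residue field $K$, then $K\ec F$.
\end{enumerate}

\begin{theorem}[\cite{ADF23}]
If (R4) holds, then the existential theory of the valued field $\Fq\ls{t}$ with a parameter for $t$ is decidable.
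\end{theorem}

Dittmann \cite{Dit26} has shown, again under (R4), that the existential theory of a henselian valued field over a trivially valued subfield is determined by the residue field whenever the valuation ring is formally smooth over that subfield, and has applied this to the completions of function fields.
Such transfer theorems in turn imply (R4) \cite[Remark~4.17]{ADF23}, so to make them unconditional one has to prove (R4) itself.

Statement (R4) is known if $K$ is perfect \cite[Theorem~17]{Kuh04} or pseudo-algebraically closed. For a given finitely generated $F/K$, it is known after a finite purely inseparable extension of $K$ \cite{KK26}.
None of this covers $K=\Fq\ls{t}$.
For general $K$, the resolution of threefolds by Cossart and Piltant \cite{CP19} gives (R4) in transcendence degree at most $3$. This has the following consequence, where an \emph{$\exists_n$-sentence} is a prenex existential sentence with at most $n$ quantifiers, and $\Lr$, $\Lv$ are the languages of rings and of valued fields.

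\begin{theorem}[{\cite[Corollary~1.5]{AF26}}]
The truth in $\Fq\ls{t}$ of $\exists_4$-sentences of $\Lr(t)$, and of $\exists_3$-sentences of $\Lv(t)$, is decidable.
\end{theorem}

We prove (R4) in every transcendence degree $n\geq 1$, for all primes $p$ with
\begin{equation}\label{eq:bound}\tag{$*$}
p(p-1)>(n-1)\cdot n!.
\end{equation}

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro-main}
Assume \eqref{eq:bound}. Then (R4) holds for all extensions $F/K$ of characteristic $p$ and transcendence degree at most $n$.
\end{theorem}

The threshold for $p$ is roughly $\sqrt{(n+1)!}$. For $n=4,5,6,7$, condition \eqref{eq:bound} holds for $p\geq 11, 23, 61, 179$, respectively.
It does not involve the degrees or the number of the equations defining $F$, in contrast with bounds obtained by transfer from characteristic zero.

\begin{theorem}[Theorem~\ref{thm:decidable}, Theorem~\ref{thm:fs}]
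Assume \eqref{eq:bound}, and let $q$ be a power of $p$.
\begin{enumerate}
\item It is decidable whether a variety of dimension at most $n$ over $\Fq(t)$ has an $\Fq\ls{t}$-point. The truth in $\Fq\ls{t}$ of $\exists_{n+1}$-sentences of $\Lr(t)$, and of $\exists_n$-sentences of $\Lv(t)$, is decidable.
\item Let $(K,v)$ be a henselian non-trivially valued field whose valuation ring is formally smooth over a subfield $C$ of characteristic $p$. The existential $\Lr(C)$-theory of $Kv$ determines which $\exists_n$-sentences of $\Lv(C)$ hold in $(K,v)$.
\end{enumerate}
\end{theorem}

These results fall short of the full statement (R4): for fixed $p$ they reach only bounded dimension, and for $p\leq 7$ they do not go beyond dimension $3$.

The difficulty with imperfect fields already shows on curves.

\begin{example}\label{ex:wound}
Let $k$ have characteristic $p$ and let $t\in k\setminus k^p$. The curve $y^p-y=tx^p$ is one of Russell's forms of the additive group \cite{Rus70}: over $k(t^{1/p})$ it is an affine line with coordinate $z=y-t^{1/p}x$.
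Over a henselian valued field containing $k$ with residue field $k$, it has points with any small value of $|z|$. It has none with $|z|>1$, since the residue of $y/x$ would be a $p$-th root of $t$.
Thus a rational point can be moved up to radius $1$ and no further, much as a real point is confined to its oval.
The regular completion of the curve has genus $(p-1)(p-2)/2$, and its point at infinity has degree $p$.
\end{example}

To prove Theorem~\ref{thm:intro-main}, we regard a valuation on $F$ as a point of a model $X$ over a valued field, and try to move this point along a curve until the valuation is closer to being an Abhyankar valuation.
In Section~\ref{sec:discs} we show that the only obstacle is a \emph{barrier} as in the example, and that each barrier costs the curve about $p(p-1)/2$ of its genus.
In Section~\ref{sec:main} we pass a single curve through $r$ independent copies of the valuation. Its genus is about $r(n-1)\,n!/2$, so under \eqref{eq:bound} some copy meets no barrier.
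Section~\ref{sec:applications} contains the consequences for existential theories.

Several ingredients have a history. Reducing to Abhyankar valuations one curve at a time is familiar from \cite{Ked11,Tem13}.
The factor $n!$ comes from comparing the dimension of a linear system with its degree, as in Albanese's projection method; see \cite{Lip75}.
Proposition~\ref{prop:harnack} is a relative of the genus inequality for constant reductions \cite{Mat87,GMP89}, with an extra term for the points at infinity.
What appears to be new is the use of many copies of one valuation, together with the lower bound for the genus of a barrier.

\section{Properties of discs on curves}\label{sec:discs}

In this section $\Omega$ is a maximal (that is, spherically complete) valued field of characteristic $p>0$, with absolute value satisfying $|\Omega^\times|=\mathbb{R}_{>0}$ and with residue field $k$.
Let $\Omega^a$ be its completed algebraic closure, with residue field $k^a$.
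Let $C$ be a geometrically integral curve over $\Omega$, and let $\mathcal{C}$ be the Berkovich analytification of the smooth projective model of $\Omega^a(C)$.

We use two classical results. The first is the \emph{Stability Theorem} \cite[Theorem~1.1]{Kuh10}: a valued function field over a defectless field is defectless if equality holds in Abhyankar's inequality. Maximal fields are defectless.
The second is \emph{Tate's Theorem} \cite{Tat52}: if a regular extension $k_1/k$ is a function field in one variable of genus $g$, and $k_1k^a/k^a$ has genus $g'$, then $p-1$ divides $2(g-g')$.

By a \emph{disc on $C$} we mean an open subset of $\mathcal{C}$ together with an isomorphism $z$ onto the open unit disc, such that the centre $x=z^{-1}(0)$ is a smooth $\Omega$-point of $C$. The coordinate $z$ need not be defined over $\Omega$.
For $0<\rho<1$, let $D_\rho$ be the closed disc $|z|\leq\rho$, and let $|\cdot|_\rho$ be the absolute value on $\Omega^a(C)$ given by its Gauss point.
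Its residue field is $k^a(\bar z)$, where $\bar z$ is the residue of $z/c$ for some $c\in\Omega$ with $|c|=\rho$.
The \emph{reduction at $\rho$} of a function $f\neq0$ is the residue of $f/b$, where $b\in\Omega$ and $|b|=|f|_\rho$. It is well defined up to $k^\times$.

The following facts are read off from Newton polygons.
The map $\rho\mapsto|f|_\rho$ is continuous.
The order of the reduction of $f$ at a finite point is the number of zeros minus the number of poles of $f$ in the corresponding residue disc.
If the reduction has order $j$ at $\bar z=0$, then for $\rho'$ slightly smaller than $\rho$ we have $|f|_{\rho'}=|f|_\rho(\rho'/\rho)^j$, and the reduction at $\rho'$ is a constant multiple of $\bar z^j$.
If it has order $j$ at $\infty$, the same holds for $\rho'$ slightly larger than $\rho$ with $-j$ in place of $j$.
Finally, if $f$ has no zeros or poles in $D_\rho$, then $|f-f(x)|<|f(x)|$ throughout $D_\rho$.

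\begin{definition}
Let $k_\rho\subseteq k^a(\bar z)$ be the residue field of $(\Omega(C),|\cdot|_\rho)$. It is a function field in one variable over $k$.
Let $P_\rho^-$ and $P_\rho^+$ be the restrictions to $k_\rho$ of the places $\bar z=0$ and $\bar z=\infty$.
We call $\rho$ \emph{rational} if $P_\rho^-$ has degree $1$ over $k$.
We call $\rho$ a \emph{barrier} if it is rational and $P_\rho^+$ has degree greater than $1$.
\end{definition}

\begin{lemma}\label{lem:dichotomy}
Fix a disc on $C$ and let $0\leq\rho_0<1$. Either there is a barrier $\rho\leq\rho_0$, or there is $\rho_1>\rho_0$ such that every $\rho<\rho_1$ is rational.
\end{lemma}
\begin{proof}
Considering the supremum of those $\rho_1$ below which all radii are rational, we see that it suffices to prove three statements:
\begin{enumerate}
\item all sufficiently small radii are rational;
\item if $P_\rho^+$ has degree $1$, then all $\rho'$ slightly larger than $\rho$ are rational;
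\item if all $\rho'<\rho$ are rational, then so is $\rho$.
\end{enumerate}

For (2), let $\nu$ be the additive valuation on $\Omega(C)$ obtained by composing $|\cdot|_\rho$ with $P_\rho^+$.
For each $f$, we have $\nu(f)>0$ (respectively $\nu(f)=0$) if and only if $|f|_{\rho'}<1$ (respectively $|f|_{\rho'}=1$) for all $\rho'$ slightly larger than $\rho$.
Let $u\in\Omega(C)$ lift a uniformiser of $P_\rho^+$.
Both $\Omega(C)$ and $\Omega(u)$ have residue field $k$ and value group $\mathbb{R}\oplus\mathbb{Z}\nu(u)$ under $\nu$.
By the Stability Theorem, $\Omega(C)$ lies in the henselisation of $(\Omega(u),\nu)$.

Like every finite subextension of a henselisation, $\Omega(C)$ is therefore generated over $\Omega(u)$ by a Hensel root. That is, $\Omega(C)=\Omega(u,y)$, where $\nu(y)>0$ and $h(y)=0$ for a monic polynomial $h$ over $\Omega(u)$ with $\nu$-integral coefficients and $\nu(h'(0))=0$.
These finitely many conditions persist for $|\cdot|_{\rho'}$ when $\rho'$ is slightly larger than $\rho$.
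Then $y$ lies in the henselisation of $(\Omega(u),|\cdot|_{\rho'})$, so $k_{\rho'}$ is the residue field of $\Omega(u)$.
The reduction $\bar u$ of $u$ at $\rho'$ is a constant times a non-zero power of $\bar z$. Hence $k_{\rho'}=k(\bar u)$, and $P_{\rho'}^-$ is the zero or the pole of $\bar u$. This proves (2).

The same argument proves (1), taking for $\nu$ the composite of the order of vanishing at $x$ with the valuation of $\Omega$, and for $u$ a local parameter at $x$.

For (3), let $f\in\Omega(C)$ with $|f|_\rho\leq1$ have a residue which takes the finite value $\alpha\in k^a$ at $\bar z=0$. Lift $\alpha$ to $\tilde\alpha\in\Omega^a$.
Then $|f-\tilde\alpha|_{\rho'}<1$ for $\rho'$ slightly smaller than $\rho$, so $\alpha\in k_{\rho'}$. As $\rho'$ is rational, $\alpha\in k$.
\end{proof}

\begin{lemma}\label{lem:geometric}
If $\rho$ is rational, then $k_\rho/k$ is regular and $k_\rho k^a=k^a(\bar z)$.
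\end{lemma}
\begin{proof}
Regularity follows from the existence of a place of degree $1$.
Choose $u\in\Omega(C)$ whose residue $\bar u$ is transcendental over $k$. Writing $h$ for henselisations with respect to $|\cdot|_\rho$, we have
\[
[k^a(\bar z):k^a(\bar u)]\leq[\Omega^a(C)^h:\Omega^a(u)^h]\leq[\Omega(C)^h:\Omega(u)^h]=[k_\rho:k(\bar u)]=[k_\rho k^a:k^a(\bar u)].
\]
The first equality is the Stability Theorem, as all value groups are $\mathbb{R}_{>0}$. The second holds by regularity.
\end{proof}

In general a barrier can have genus zero, since $P_\rho^+$ may be a non-rational point on a projective line. The next lemma shows that this changes in the presence of a differential without zeros or poles.

\begin{lemma}\label{lem:genus}
Let $\rho$ be a barrier. Suppose that some non-zero differential $\omega$ of $\Omega(C)/\Omega$ has no zeros or poles in $D_\rho$.
Then $P_\rho^+$ has degree at least $p$, and $k_\rho/k$ has genus at least $(p-1)(p-2)/2$.
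\end{lemma}
\begin{proof}
Choose $u\in\Omega(C)$ whose residue $\bar u$ is a separating element of $k_\rho/k$. By Lemma~\ref{lem:geometric}, $d\bar u/d\bar z\neq0$.
Write $\omega=f\,du$, and scale $\omega$ by an element of $\Omega$ so that $|f|_\rho=1$.
Let $z'=z/c$ with $|c|=\rho$. The function $f\,du/dz'$ has no zeros or poles in $D_\rho$, so its residue $\bar f\,d\bar u/d\bar z$ is a non-zero constant.
Thus the differential $\bar\omega=\bar f\,d\bar u$, which is defined over $k_\rho$, is a constant multiple of $d\bar z$.

The only pole of $\bar\omega$ on $\mathbb{P}^1_{k^a}$ is $\infty$. This point is therefore fixed by $\mathrm{Aut}(k^a/k)$, and so it is the only place above $P_\rho^+$.
It follows that the residue field of $P_\rho^+$ is purely inseparable over $k$. Since $\rho$ is a barrier, its degree is divisible by $p$.

Let $Z$ be the regular projective model of $k_\rho$, and let $g$ be its genus.
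We view $\bar\omega$ as a rational section of the dualising sheaf of $Z$, which is invertible of degree $2g-2$.
The normalisation $\mathbb{P}^1_{k^a}\to Z_{k^a}$ is an isomorphism over the smooth locus. Hence the divisor of $\bar\omega$ is supported on $P_\rho^+$ and the non-smooth points of $Z$.
A regular point with separable residue field is smooth, so all these points have degree divisible by $p$. Therefore $p\mid 2g-2$.
By Tate's Theorem, $2g=(p-1)j$ for some integer $j\geq0$. Then $j\equiv-2\pmod p$, and so $j\geq p-2$.
\end{proof}

Both bounds are attained in Example~\ref{ex:wound}. We now prove our analogue of Harnack's inequality.

\begin{proposition}\label{prop:harnack}
Let $r\geq 1$ discs on $C$ be given, with rational radii $\rho_1,\dotsc,\rho_r$ such that the corresponding closed discs $D_1,\dotsc,D_r$ are pairwise disjoint.
Let $k_i$ and $P_i^\pm$ be the associated function fields and places, let $g_i$ be the genus of $k_i$, and let $d_i=\deg P_i^+$.
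Then the genus $g$ of $\Omega(C)/\Omega$ satisfies
\[ g\geq\sum_{i=1}^r g_i+\sum_{i=2}^r(d_i-1). \]
\end{proposition}
\begin{proof}
Let $x_i$ be the centre and $\xi_i$ the Gauss point of $D_i$.
For large $N$, the Riemann--Roch space $H\subseteq\Omega(C)$ of the divisor $N(x_1+\dotsb+x_r)$ has dimension $Nr+1-g$.
Give $H$ the norm $\|f\|=\max_i|f(\xi_i)|$.
Since $\Omega$ is spherically complete with value group $\mathbb{R}_{>0}$, the space $H$ has an orthonormal basis \cite[\S2.4.4]{BGR84}.
Hence the $k$-vector space
\[ \bar H=\{(\bar f_1,\dotsc,\bar f_r) : f\in H,\ \|f\|\leq1\}\subseteq k_1\times\dotsb\times k_r, \]
where $\bar f_i$ is the residue of $f$ at $\xi_i$, also has dimension $Nr+1-g$.

Let $f\in H$ with $\|f\|\leq1$. Counting poles in residue discs shows that $\bar f_i$ has a pole of order at most $N$ at $P_i^-$, and no pole outside $\{P_i^-,P_i^+\}$.
We claim that the values $\bar f_i(\infty)$ are finite and independent of $i$.

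We may assume that $f$ is not constant.
The open set $U=\mathcal{C}\setminus\bigcup_iD_i$ is connected, because each $D_i$ is surrounded by a connected annulus. Its closure is the compact set $U\cup\{\xi_1,\dotsc,\xi_r\}$, on which $f$ has no poles.
Let $R$ be the larger of $1$ and the maximum of $|f|$ on this closure.
The map $f$ is open, so $f(U)$ is a connected open subset of the affine line contained in the closed disc of radius $R$.
The Gauss point of that disc is not an interior point of it, so $f(U)$ lies in a single residue disc.
If $R>1$, then $|f|=R$ at some point of $U$, hence on all of $U$, hence at the $\xi_i$. This contradicts $\|f\|\leq1$.
So $R=1$, and there is $\alpha\in\Omega^a$ with $|\alpha|\leq1$ and $|f-\alpha|<1$ on $U$. Applying this on the annulus around $D_i$ gives $\bar f_i(\infty)=\bar\alpha$, which proves the claim.

The image of $\bar H$ in $k_1$ therefore lies in the Riemann--Roch space of $NP_1^-$. The kernel of $\bar H\to k_1$ lies in the product of the Riemann--Roch spaces of the divisors $NP_i^--P_i^+$ for $i\geq2$. For large $N$ we obtain
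\[ Nr+1-g\leq(N+1-g_1)+\sum_{i=2}^r(N+1-g_i-d_i), \]
which is the assertion.
\end{proof}

\section{Existential closedness in valued function fields}\label{sec:main}

Fix a large field $K$ of characteristic $p$. All valuations and absolute values in this section are trivial on $K$.

Let $L/K$ be an extension with an absolute value. We write
$\gr L=\bigoplus_{s>0}\{|f|\leq s\}/\{|f|<s\}$
for its graded ring, $\lt(f)\in\gr L$ for the initial form of $f\in L^\times$, and $\Phi(L)$ for the fraction field of $\gr L$.
The part of $\gr L$ with degrees in a finitely generated subgroup of $|L^\times|$ is a Laurent polynomial ring over the residue field $\tilde L$.
Hence $\Phi(L)$ is a directed union of purely transcendental extensions of $\tilde L$, and
\[ a(L):=\trdeg(\Phi(L)/K)=\trdeg(\tilde L/K)+\dim_{\mathbb{Q}}(|L^\times|\otimes\mathbb{Q}). \]
Abhyankar's inequality says that $a(L)\leq\trdeg(L/K)$.

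\begin{definition}
The absolute value on $L$ is \emph{admissible} if $K\ec\tilde L$.
\end{definition}

An infinite field is existentially closed in its purely transcendental extensions, so admissibility is equivalent to $K\ec\Phi(L)$. It implies that $\Phi(L)/K$ is regular.

\begin{lemma}\label{lem:copies}
Let $F/K$ carry an admissible absolute value, and let $r\geq1$. Then $F/K$ is regular, and $M=\Frac(F^{\otimes r})$ carries an admissible absolute value which extends the given one on each factor and satisfies $\Phi(M)=\Frac(\Phi(F)^{\otimes r})$.

If $g_1,\dotsc,g_s$ lie in one factor and have $K$-linearly independent initial forms, and $b_1,\dotsc,b_s$ lie in the field generated by the other factors, then $|\sum_jg_jb_j|=\max_j|g_j||b_j|$.
\end{lemma}
\begin{proof}
All tensor products are over $K$. Since $K$ is trivially valued, every finite-dimensional subspace of a non-archimedean normed $K$-vector space has a basis with linearly independent initial forms.
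It follows that the tensor product norm satisfies $\gr(A\otimes B)=\gr A\otimes\gr B$.
A normed algebra whose graded ring is a domain is itself a domain, and its norm is multiplicative.
As $\Phi(F)/K$ is regular, this applies to $F\otimes K^{\mathrm{alg}}$ and to $F^{\otimes r}$, and gives all assertions except admissibility.
For the latter, a product of varieties with dense $K$-points has dense $K$-points, so $K\ec\Frac(\Phi(F)^{\otimes r})$.
\end{proof}

For the next three statements, let $F/K$ be finitely generated of transcendence degree $n$, with an admissible absolute value such that $a:=a(F)<n$. The absolute value is then non-trivial, so $a\geq1$ and $n\geq2$.

As $F/K$ is regular, $F$ is the function field of a geometrically integral hypersurface $X\subseteq\mathbb{P}^{n+1}_K$, of some degree $d$.
For $m\geq1$, we identify $V=H^0(X,\mathcal{O}(m))$ with the subspace of $F$ of polynomials of degree at most $m$ in affine coordinates. Put $N=\dim V$ and $r=N-n+1$. As $m\to\infty$,
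\begin{equation}\label{eq:r}
r=\frac{d\,m^n}{n!}+O(m^{n-1}).
\end{equation}
Let $W$ be the generic $(n-1)$-dimensional subspace of $V$, defined over the function field $K(W)$ of the Grassmannian. Let $C\subseteq X_{K(W)}$ be its zero scheme.
By Bertini's theorem \cite[\S6]{Jou83}, $C$ is a geometrically integral complete intersection curve. By adjunction, its arithmetic genus satisfies
\begin{equation}\label{eq:genus}
2p_a(C)-2=d\,m^{n-1}\big(d+(n-1)m-n-2\big).
\end{equation}
Let $x_1,\dotsc,x_r$ be independent generic points of $C$ over $K(W)$, and put $M=K(W)(x_1,\dotsc,x_r)$.

\begin{lemma}\label{lem:generic}
The $x_i$ are independent generic points of $X$ over $K$, and $W$ is the space of sections vanishing at all of them. In particular $M=\Frac(F^{\otimes r})$.
\end{lemma}
\begin{proof}
The ideal of a complete intersection is saturated. So $V_{K(W)}/W$, which has dimension $r$, embeds into the function field of $C$.
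Evaluation at $r$ independent generic points is then injective on this space.
Thus $W$ is the kernel of evaluation, and $M=K(x_1,\dotsc,x_r)$.
The Grassmannian has dimension $(n-1)r$, so $\trdeg(M/K)=(n-1)r+r=nr$.
\end{proof}

We give $M$ the absolute value from Lemma~\ref{lem:copies}.
For each $i$, put $E_i=K(W)(x_j : j\neq i)$. Evaluation at $x_i$ is an isomorphism $E_i(C)\to M$.
The next lemma says that $x_i$ is far from being an Abhyankar point of the curve $C$ over $E_i$.

\begin{lemma}\label{lem:pinned}
If $m$ is large, then $a(E_i)=a(M)$ for all $i$. That is, $\tilde M/\tilde E_i$ is algebraic and $|M^\times|/|E_i^\times|$ is a torsion group.
\end{lemma}
\begin{proof}
Choose a basis $f_1,\dotsc,f_N$ of $V$ with linearly independent initial forms. Let $Y\subseteq\mathbb{P}^{N-1}_K$ be the variety with generic point $y=(\lt f_1:\dotsb:\lt f_N)$.
It is geometrically integral and lies in no hyperplane.
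We have $1\in V$, and every element of $F$ is a quotient of polynomials. So for large $m$ the extension $\Phi(F)/K(y)$ is algebraic, and $\dim Y=a$.
The $r$ copies $y_1,\dotsc,y_r\in Y(\Phi(M))$ of $y$ are independent generic points.

For a set $J$ of $r$ indices, let $\Delta_J=\det(f_j(x_i))_{i\leq r,\,j\in J}$. All terms of this determinant have the same absolute value.
The corresponding determinant of initial forms is non-zero, because the $\lt f_j$ are linearly independent and the $y_i$ are independent generic points. It therefore equals $\lt\Delta_J$.
The $\Delta_J$ are the Pl\"ucker coordinates of the annihilator of $W$, so their ratios lie in $K(W)$.
The $\lt\Delta_J$ are the Pl\"ucker coordinates of the linear span $\Lambda$ of $y_1,\dotsc,y_r$.
Hence $\Lambda$ is defined over $\Phi(E_i)$, and so are the $y_j$ with $j\neq i$.

Consider the projection $Y\dashrightarrow\mathbb{P}^{n-1}$ from the $r-1$ points $y_j$, $j\neq i$. The image of $y_i$ is determined by $\Lambda$, so it is defined over $\Phi(E_i)$.
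This projection is generically finite onto its image.
Indeed, projection of a variety from a generic point of it lowers the dimension only if the variety contains its generic secant line, and hence is linear.
Projecting from one point at a time, we meet only varieties of dimension $a$ which span a projective space of dimension at least $n>a$, and these are not linear.
So $y_i$ is algebraic over $\Phi(E_i)$, and therefore so is $\Phi(M)$.
\end{proof}

\begin{proposition}\label{prop:improve}
Assume \eqref{eq:bound}. Then $F$ carries an admissible absolute value whose invariant $a(F)$ is at least $a+1$.
\end{proposition}
\begin{proof}
Choose $m$ so large that Lemma~\ref{lem:pinned} applies and that
\begin{equation}\label{eq:small}
p_a(C)<r\,\frac{p(p-1)}{2}-(p-1).
\end{equation}
This is possible since $2p_a(C)/r\to(n-1)\,n!$ by \eqref{eq:r} and \eqref{eq:genus}.
Enlarge the value group of $M$ to $\mathbb{R}_{>0}$ without changing the residue field $k=\tilde M$, and let $\Omega$ be a maximal immediate extension of the result.
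Then $K\ec k$, and Section~\ref{sec:discs} applies to $C_\Omega$. The $x_i$ are smooth $\Omega$-points of this curve.
We regard $F=K(X)$ as a field of functions on $C$, so that $F\subseteq E_i(C)\subseteq\Omega(C)$.

\smallskip\noindent\emph{Step 1: a disc around each $x_i$.}
Let $E_i^a\subseteq\Omega^a$ be the completed algebraic closure of $E_i$. The point $x_i$ determines a point of the analytification of the smooth projective model of $E_i^a(C)$.
By Lemma~\ref{lem:pinned}, this point is of type $1$ or $4$. By the semistable reduction theorem, such a point has a neighbourhood isomorphic to the open unit disc; see \cite{BPR13}.
Extending scalars to $\Omega^a$ and translating the coordinate, we obtain a disc on $C_\Omega$ with centre $x_i$ and coordinate $z_i$.

Let $\sigma_i<1$ be the infimum of $|z_i|$ over the $E_i^a$-points of this disc. For type $1$ we have $\sigma_i=0$, and for type $4$ the infimum is positive and not attained. Thus:
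\begin{itemize}
\item[(A)] For $0<\rho\leq\sigma_i$, the closed disc $D_\rho$ contains no $E_i^a$-point. Hence no non-zero function or differential of $E_i(C)$ has a zero or pole in it.
\item[(B)] For $\rho>\sigma_i$, the disc $D_\rho$ contains an $E_i^a$-point. Hence its Gauss point lies over a point of type $2$ or $3$, and $a(E_i(C),|\cdot|_\rho)=a(E_i)+1$.
\end{itemize}

\smallskip\noindent\emph{Step 2: for some $i$, there is no barrier $\rho\leq\sigma_i$.}
Suppose that each disc has a barrier $\rho_i\leq\sigma_i$, and let $D_i$ be the corresponding closed disc.
Choose $\pi\in F^\times$ with $|\pi|\neq1$. By (A), we have $|\pi-\pi(x_i)|<|\pi(x_i)|$ on $D_i$.
The elements $\pi(x_1),\dotsc,\pi(x_r)$ have distinct initial forms in $\Phi(M)$, so the $D_i$ are pairwise disjoint.
By (A) again, Lemma~\ref{lem:genus} applies to each $\rho_i$. The genus of $\Omega(C)$ is at most $p_a(C)$, so Proposition~\ref{prop:harnack} gives
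\[ p_a(C)\geq r\,\frac{(p-1)(p-2)}{2}+(r-1)(p-1)=r\,\frac{p(p-1)}{2}-(p-1). \]
This contradicts \eqref{eq:small}.

\smallskip
Fix such an $i$, and write $x=x_i$, $E=E_i$, $\sigma=\sigma_i$.
By Lemma~\ref{lem:dichotomy}, there is $\tau$ with $\sigma<\tau<1$ such that all $\rho<\tau$ are rational.
Choose $u_1,\dotsc,u_a\in F^\times$ with algebraically independent initial forms.
Their finitely many zeros and poles differ from $x$, and they lie outside $D_\sigma$ if $\sigma>0$. After moving $\tau$ closer to $\sigma$, we may assume that none lies in the disc $|z_i|<\tau$.

\smallskip\noindent\emph{Step 3: some $g\in F^\times$ has non-constant reduction at some $\rho<\tau$.}
Suppose not, and let $g\in F^\times$. For $c\in(\Omega^a)^\times$, the set of $\rho<\tau$ with $|g-c|_\rho<|c|$ is open.
These sets cover the interval $(0,\tau)$, and any two are equal or disjoint. By connectedness, and by considering small $\rho$, we get
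\[ |g-g(x)|_\rho<|g(x)|\qquad\text{for all }\rho<\tau. \]
Let $E'=K(x_j : j\neq i)$. By Lemma~\ref{lem:generic}, $E(C)$ is the fraction field of $F\otimes E'$, where $F$ consists of functions and $E'$ of constants.
Write a non-zero element of $F\otimes E'$ as $h=\sum_jg_jb_j$, where the $g_j\in F$ have linearly independent initial forms and the $b_j\in E'$ are non-zero. By Lemma~\ref{lem:copies},
\[ |h-h(x)|_\rho<\max_j|g_j(x)||b_j|=|h(x)|. \]
So for all $\rho<\tau$, evaluation at $x$ is an isometry $(E(C),|\cdot|_\rho)\to M$.
For $\sigma<\rho<\tau$, statement (B) then gives $a(M)=a(E)+1$, contradicting Lemma~\ref{lem:pinned}.

\smallskip\noindent\emph{Step 4: the new absolute value.}
Take $g$ and $\rho$ as in Step~3, and restrict $|\cdot|_\rho$ to $F$.
The residue field is contained in $k_\rho$, which embeds into $k\ls{s}$ over $k$ because $\rho$ is rational.
Since $K\ec k$, the field $k$ embeds over $K$ into some $K^*\succ K$. This field is large, so $K\ec K^*\ls{s}$.
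Hence $K\ec k_\rho$, and the new absolute value is admissible.

It remains to compute initial forms in $\gr(\Omega(C),|\cdot|_\rho)=\gr\Omega\otimes_kk_\rho$.
By the choice of $\tau$, we have $\lt u_j=\lt u_j(x)$. These $a$ elements lie in $\gr\Omega$ and are algebraically independent over $K$.
The element $\lt g$ is transcendental over $\Phi(\Omega)$, because the reduction of $g$ is not constant.
Thus $u_1,\dotsc,u_a,g$ have algebraically independent initial forms.
\end{proof}

We can now prove Theorem~\ref{thm:intro-main}, in a slightly stronger form.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:bound}. Let $K$ be a large field of characteristic $p$, and let $F/K$ have transcendence degree at most $n$.
If $F$ carries a valuation $v$, trivial on $K$, with $K\ec Fv$, then $K\ec F$.
\end{theorem}
\begin{proof}
We use induction on the transcendence degree, which we may take to be $n$ because \eqref{eq:bound} persists when $n$ decreases.
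We may assume that $F/K$ is finitely generated and that $v$ is non-trivial.
Then $v$ has finite rank, and so has a coarsening $w$ of rank $1$.
The field $Fw$ has smaller transcendence degree than $F$ and carries a valuation with residue field $Fv$. By induction $K\ec Fw$, so $w$ defines an admissible absolute value.

Applying Proposition~\ref{prop:improve} repeatedly, we obtain an admissible absolute value with $a(F)=n$. This is an Abhyankar valuation, and its residue field $\tilde F$ is separable over $K$.
By \cite[Theorem~1.1]{KK05}, such a valuation is centred at a smooth point of some model of $F/K$.
The smooth locus of this model has an $\tilde F$-point, and hence a $K$-point since $K\ec\tilde F$.
As $K$ is large, the $K$-points are Zariski dense, which means that $K\ec F$.
\end{proof}

\begin{remark}
The witnesses of an $\exists_{n+1}$-sentence generate an extension which is purely transcendental or has transcendence degree at most $n$.
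So under \eqref{eq:bound}, Theorem~\ref{thm:main} establishes in characteristic $p$ the hypothesis called $(\mathrm{R}4_{n+1})$ in \cite{AF26}.
\end{remark}

\section{Applications to local fields and function fields}\label{sec:applications}

Throughout this section we assume \eqref{eq:bound}, and $C$ denotes a field of parameters of characteristic $p$.
The arguments follow \cite{ADF23}, \cite{AF26} and \cite[Section~3]{Dit26}, with attention to transcendence degrees.

We use three standard facts.
\begin{itemize}
\item[(S1)] Suppose a henselian valuation is trivial on $C$ and its residue field is separable over $C$. Then in some elementary extension the residue map has a section which is the identity on $C$ \cite[Proposition~4.5]{ADF23}.
\item[(S2)] In a henselian valued field with uniformiser $\pi$, we have $x\in\mathcal{O}$ if and only if $\exists y\,(y^2-y=\pi x^2)$. We have $x\notin\mathcal{O}$ if and only if $\pi x$ has an inverse in $\mathcal{O}$.
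This translates existential $\Lv$-sentences into existential $\Lr(\pi)$-sentences. The additional witnesses are algebraic over the original witnesses, the parameters and $\pi$.
\item[(S3)] For every field $k$, the henselisation $k(t)^h$ is existentially closed in $k\ls{t}$ \cite{Gre66}. By (S2), this also holds in $\Lv$.
\end{itemize}

\begin{theorem}\label{thm:decidable}
Let $q$ be a power of $p$ and let $C=\Fq(t)$. The truth in $\Fq\ls{t}$ of the following sentences is decidable:
\begin{enumerate}
\item sentences asserting that a given $C$-variety of dimension at most $n$ has a rational point;
\item $\exists_{n+1}$-sentences of $\Lr(C)$;
\item $\exists_n$-sentences of $\Lv(C)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $T$ be the theory of henselian valued fields containing $C$ with uniformiser $t$ and residue field $\Fq$. It is computably axiomatised.
It suffices to show that each sentence $\varphi$ as above has the same truth value in all models of $T$, since one can then search for a proof of $\varphi$ or $\neg\varphi$.
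Every model contains $C^h$. So by (S3), if $\varphi$ holds in $\Fq\ls{t}$, it holds in every model.

Conversely, suppose that $\varphi$ holds in a model $(L,w)$, which we may take to be $\aleph_1$-saturated.
In case (3), we replace $\varphi$ by its translation (S2). In case (2), if there are $n+1$ algebraically independent witnesses over $C$, then $\varphi$ already holds in $C$.
So we may assume that $\varphi$ is an existential $\Lr(C)$-sentence whose witnesses have transcendence degree at most $n$ over $C$.

The finest proper coarsening of $w$ is henselian and trivial on $C$. By saturation its residue field is $\Fq\ls{t}$, which is large and separable over $C$.
By (S1), in an elementary extension of $L$ this coarsening has a section, whose image $K$ is elementarily equivalent to $\Fq\ls{t}$ over $C$.
Theorem~\ref{thm:main} applies to the field generated over $K$ by the witnesses. Hence $\varphi$ holds in $K$, and so in $\Fq\ls{t}$.
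\end{proof}

The next result is an unconditional form of \cite[Proposition~3.5]{Dit26}. Formal smoothness is meant for the topology defined by the maximal ideal, as in \cite[Definition~2.1]{Dit26}.

\begin{theorem}\label{thm:fs}
Let $(K,v)$ and $(L,w)$ be henselian non-trivially valued fields whose valuation rings contain $C$ and are formally smooth over it.
If $\Th_\exists^{\Lr(C)}(Kv)\subseteq\Th_\exists^{\Lr(C)}(Lw)$, then every $\exists_n$-sentence of $\Lv(C)$ which holds in $(K,v)$ also holds in $(L,w)$.
\end{theorem}
\begin{proof}
Formal smoothness over $C$ is an elementary property \cite[Corollary~2.10]{Dit26}, so we may pass to elementary extensions freely.
We first construct a complete discretely valued field $K'$, with valuation ring formally smooth over $C$, whose residue field is an elementary extension of $Kv$ and which satisfies the same $\exists_n$-sentences of $\Lv(C)$ as $(K,v)$.

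Suppose that $Kv/C$ is separable. By (S1), we may assume that $K$ contains a lift $k\supseteq C$ of its residue field. Put $K'=k\ls{t}$; its valuation ring is formally smooth over $C$ by \cite[Proposition~2.13(1)]{Dit26}.
As $K$ contains a copy of $k(t)^h$, existential sentences pass from $K'$ to $K$ by (S3).
Conversely, let $\varphi$ be an $\exists_n$-sentence true in $K$, and let $F$ be generated over $k$ by its witnesses.
Then $v$ extends to a valuation on $F'=\Frac(F\otimes_kK')$ which is trivial on $K'$ with residue field $K'$.
Its composite $v'$ with the $t$-adic valuation extends $v|_F$ and has uniformiser $t$.
So the translation (S2) of $\varphi$ holds in the henselisation of $(F',v')$. This field has transcendence degree at most $n$ over $K'$. Since $K'$ is henselian, it still carries a valuation trivial on $K'$ with residue field $K'$.
By Theorem~\ref{thm:main}, $\varphi$ holds in $K'$.

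Suppose that $Kv/C$ is not separable. Then $v$ has a uniformiser \cite[Proposition~2.13(2)]{Dit26}. Take $(K,v)$ to be $\aleph_1$-saturated, and let $K'$ be the residue field of the finest proper coarsening of $v$.
It is complete and discretely valued, its valuation ring is formally smooth over $C$, and it is separable over $C$ \cite[Lemma~2.3, Proposition~2.13(3)]{Dit26}.
By the version of (S1) for two valuations \cite[Lemma~3.3]{Dit26}, in an elementary extension $K^*$ the coarsening has a section over $C$.
Its image $K''$ is a valued subfield of $K^*$ which is elementarily equivalent to $K'$ over $C$ and contains a uniformiser of $K^*$.
Existential sentences pass from $K''$ to $K^*$. Conversely, $\exists_n$-sentences pass from $K^*$ to $K''$ by (S2) and Theorem~\ref{thm:main}.

This completes the construction of $K'$.
By the hypothesis on residue fields, we may replace $L$ by an elementary extension so that the residue field of $K'$ embeds into $Lw$ over $C$. We then construct $L'$ in the same way.
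An embedding over $C$ between the residue fields of two complete discrete valuation rings, both formally smooth over $C$, lifts to a local embedding of $C$-algebras \cite[Lemma~2.25]{Dit26}.
So $K'$ embeds into $L'$ as a valued field over $C$, and the theorem follows.
\end{proof}

\begin{corollary}
Let $F/K$ be a separable function field in one variable of characteristic $p$.
Suppose that $K$ is finite, or that $K$ is a computable pseudo-algebraically closed field with free absolute Galois group, a splitting algorithm and decidable $p$-independence.
Then it is decidable whether a given boolean combination of $\exists_n$-sentences of $\Lv(F)$ holds in all but finitely many completions of $F/K$.
\end{corollary}
\begin{proof}
Let $T$ be the theory of henselian non-trivially valued fields whose valuation ring contains $F$ and is formally smooth over it. It is computably enumerable \cite[Remark~2.11]{Dit26}, and every non-principal ultraproduct of completions is a model \cite[Corollary~2.22]{Dit26}.
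Let $\varphi$ be an $\exists_n$-sentence. By Theorem~\ref{thm:fs} and compactness, there is an existential $\Lr(F)$-sentence $\varphi^*$ such that $\varphi$ holds in a model of $T$ exactly when $\varphi^*$ holds in its residue field. We can find $\varphi^*$ by enumerating proofs.
This reduces the problem to the $\Lr(F)$-theory of almost all residue fields of $F/K$, which is decidable by \cite[Lemma~4.5]{DF} in the first case and by \cite[Theorem~1.7]{Dit26} in the second.
\end{proof}

\end{document}
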